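\documentclass[11pt,journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\SZK{\mathsf{SZK}}
\def\NISZK{\mathsf{NISZK}}
\def\coNISZK{\mathsf{coNISZK}}
\def\EA{\mathsf{EA}}
\def\poly{\mathrm{poly}}

\title{Universal Batch Verification of\\ Statistical Zero Knowledge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A protocol is given that verifies $k$ length-$n$ instances of any
problem in $\SZK$, in honest-verifier statistical zero knowledge, with
$k^{2/3}\poly(n,\log k)$ bits of communication. Nontrivial batch
verification was previously known only for the non-interactive
subclass $\NISZK$. The protocol groups distinct instances into blocks,
and chains the blocks by hashing the seed of each together with the
output of its neighbor. The verifier does not know how much entropy
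either of these contributes, but it knows the sum. One string can
therefore seed all the blocks in turn. With $r\le k^{1/3}$ rounds, the
communication is $(k/r)\poly(n,\log k)$.

A converse is also proved. Unless $\coNISZK\subseteq\NISZK/\poly$, the
product of the number of rounds and the communication must grow
linearly in $k$. Under this assumption the tradeoff above has the
optimal exponent, and the polylogarithmic dependence on $k$ that is
known for $\NISZK$ does not extend to $\SZK$.
\end{abstract}

\section{Introduction}

A statistical zero-knowledge proof convinces a verifier that a
statement is true while showing it nothing that it could not have
generated alone. In batch verification there are $k$ statements, and
one wishes to prove all of them with much less communication than $k$
separate proofs would take.

Let $\Pi$ be a promise problem. A \emph{batch protocol} for $\Pi$ takes
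instances $x_1,\dots,x_k$ of length~$n$ and a security
parameter~$\lambda$. The verifier runs in time $\poly(n,k,\lambda)$ and
the prover is unbounded. A \emph{round} is a message from the verifier
followed by a reply, both of lengths fixed in advance. There are three
errors. When all $x_i$ are yes-instances, the \emph{completeness error}
is the probability of rejection, and the \emph{simulation error} is the
statistical distance between the verifier's view (its coins and the
messages) and the output of a polynomial-time simulator. When some
$x_i$ is a no-instance, the \emph{soundness error} is the largest
probability of acceptance over all provers. Zero knowledge thus refers
throughout to the honest verifier. The class $\SZK$ consists of the
problems that have such a protocol for $k=1$ with negligible errors.
Its subclass $\NISZK$ allows only one message from the prover, sent
after a common random string is drawn~\cite{GSV99}.

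Kaslasi \emph{et al.}~\cite{KRRSV} asked whether every problem in
$\SZK$ has a batch protocol that substantially improves on repetition.
For $\NISZK$ they gave one with $\poly(n)+k\,\poly(\log n,\log k)$ bits
of communication. Kaslasi, Rothblum and Vasudevan~\cite{KRV} obtained a
public-coin version that tolerates malicious verifiers, and Mu
\emph{et al.}~\cite{MNRV} brought the communication for $\NISZK$ down
to $\poly(n,\log k)$. The question for $\SZK$ was left open, and to our
knowledge no protocol for the whole class has improved on
$k\,\poly(n)$.

The difficulty lies in what the verifier knows. An instance of the
complete problem for $\NISZK$ states an entropy threshold, from which
the lengths of all hash values can be chosen. A general instance
of $\SZK$ involves entropies that the verifier cannot compute and that
the prover may not disclose. The verifier is then in the position of a
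transmitter that does not know its channel. For that situation,
\c{S}a\c{s}o\u{g}lu and Wang~\cite{SW} devised a polarization method
that combines \emph{distinct} channels. They split the available
capacity between two complementary channels, and form a chain in which
one member of each pair is combined with the other member of the
neighboring pair. The resulting circuit does not depend on the
underlying channel, and its unconnected ends cost a fraction of the
length that vanishes as the chain grows.

We use such a chain to answer the question of~\cite{KRRSV}. Every
problem in $\SZK$ will be shown to have, for each $1\le r\le k$, a batch
protocol with at most $r$ rounds, errors at most $2^{-\lambda}$, and
\begin{equation}\label{eq:main}
\big(k/r+\sqrt{kr}\,\big)\,\poly(n,\lambda,\log k)
\end{equation}
bits of communication. The choice $r=\lfloor k^{1/3}\rfloor$ makes the
first factor $O(k^{2/3})$. We begin with blocks of instances whose
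entropies are nearly equal, and then remove this restriction.
Appendix~A shows that the term $k/r$ is unavoidable unless $\NISZK$ is
non-uniformly closed under complement.

\section{Method}\label{sec:method}

Logarithms are to base~$2$. Two random variables are \emph{within
$\delta$} if their statistical distance is at most~$\delta$. We fix
$$
\kappa=\lambda+2\lceil\log k\rceil+4.
$$

The first step is to turn instances into channels. We use the
completeness theorem and polarization lemma of Sahai and
Vadhan~\cite{SV}. For every $\Pi\in\SZK$ there is an algorithm that,
given $x$ and~$t$, runs in time $\poly(|x|,t)$ and outputs two circuits.
Their output distributions are at distance at least $1-2^{-t}$ if $x$
is a yes-instance, and at most $2^{-t}$ if $x$ is a no-instance. These
distributions define a binary-input channel~$W_x$.

Take $t=2\kappa$ and use $W_x$ independently $\kappa$ times. After
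padding, this gives a circuit
$$
f_x\colon\{0,1\}^\ell\to\{0,1\}^\ell,
\qquad \kappa\le\ell\le\poly(n,\kappa),
$$
with the same $\ell$ for all $x$ of length~$n$. The first $\kappa$ input
bits, which we call the \emph{secret}, are the channel inputs. The
others supply the noise. For a yes-instance, a uniform secret can be
decoded from the output with error probability at most $2^{-\kappa}$.
For a no-instance, the outputs under any two secrets are
within~$2^{-\kappa}$.

A \emph{block} is a list of $g$ instances, in general distinct. Its
\emph{seed} is a string $U$ of $N=g\ell$ bits, holding one input for
each of the $g$ circuits. Its \emph{output} $Y=f(U)\in\{0,1\}^N$ is the
list of their outputs, and its \emph{secret} $B=B(U)$ is the modulo-$2$
sum of their secrets. In the notation of~\cite{SW}, each bit of $B$
sees the channel obtained by merging the $g$ channels $W_x$ with the
operation $(W,V)^-$. For a uniform seed, a block has two properties.
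\begin{itemize}
\item[(a)] If all its instances are yes-instances, then $B$ can be
decoded from $Y$ with error probability at most $g2^{-\kappa}$.
\item[(b)] If it contains a no-instance, then any guess based on $Y$
equals $B$ with probability at most $2\cdot2^{-\kappa}$.
\end{itemize}
The first is a union bound. For the second, regenerate the output of
the no-instance from the all-zero secret. This moves the law of $(Y,B)$
by at most $2^{-\kappa}$, and leaves $B$ uniform and independent of~$Y$.

A single block with $g=k$ already gives a protocol: the verifier sends
$Y$ and asks for~$B$. This takes more than $k\ell$ bits. We will instead
use $K$ smaller blocks $f_1,\dots,f_K$, and transmit the output of only
one of them. We assume that $K\le k$, that $gK\le2k$, and that every
$x_i$ occurs in some block. The blocks may depend on a random
variable~$\Sigma$, which the verifier draws and announces.

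Given $\Sigma$, let $\imath_j(y)=-\log\Pr[f_j(U)=y]$ for a
uniform~$U$. The output $y$ has exactly $2^{N-\imath_j(y)}$ preimages.
A block therefore splits the $N$ bits of its seed into two
complementary parts: $\imath_j(Y)$ bits that show in the output, and
$N-\imath_j(Y)$ bits that remain hidden. Call the blocks
\emph{$\Delta$-balanced}, for an integer $\Delta$, if there is a number
$\bar H$ such that
\begin{equation}\label{eq:balanced}
\Pr\big[\,|\imath_j(f_j(U))-\bar H|>\Delta\,\big]\le2^{-\kappa},
\quad 1\le j\le K,
\end{equation}
where $U$ is uniform and independent of~$\Sigma$. We assume this for the
rest of the section. The verifier will use $\Delta$ but not~$\bar H$.

Under \eqref{eq:balanced}, the hidden part of one block and the output
of the next together hold $N\pm2\Delta$ bits, whatever $\bar H$ may be.
This is about enough to make a new seed. Set
$$
s=2\Delta+4\kappa,\qquad m=4\Delta+5\kappa,
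$$
and let $h\colon\{0,1\}^{2N+s}\to\{0,1\}^{N+m}$ be multiplication by a
uniformly random binary Toeplitz matrix. The image of every nonzero
vector is uniform. Two distinct inputs therefore collide with
probability $2^{-N-m}$, and agree in the first $N$ output bits with
probability~$2^{-N}$. Write $\Omega=(\Sigma,h)$. The following describes
one link of the chain.

\begin{proposition}\label{prop:link}
Fix $j<K$. Let $U,U',P^*\in\{0,1\}^N$ and $S\in\{0,1\}^s$ be uniform,
and independent of each other and of~$\Omega$. Let $Y=f_j(U)$, $B=B(U)$,
$Y'=f_{j+1}(U')$, and
$$
(P,M)=h(U,Y',S),
$$
where $P$ has $N$ bits and $M$ has $m$ bits.
\begin{itemize}
\item[(i)] $(\Omega,P,Y,B)$ is within $4\cdot2^{-\kappa}$ of
$(\Omega,P^*,Y,B)$.
\item[(ii)] $(U,Y')$ can be decoded from $(\Omega,P,Y,M)$ with error
probability at most $3\cdot2^{-\kappa}$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $Z=(U,Y',S)$, and let $\mathcal T$ be the event that $\imath_j(Y)$
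and $\imath_{j+1}(Y')$ both differ from $\bar H$ by at most~$\Delta$.
By~\eqref{eq:balanced}, $\mathcal T$ fails with probability at most
$2\cdot2^{-\kappa}$.

For (i), write $p$ for probabilities given $\Sigma$. There are
$2^\kappa$ secrets, so the pairs $(y,b)$ with
$p(y,b)<2^{-2\kappa}p(y)$ have total probability at most $2^{-\kappa}$.
Suppose that $\mathcal T$ holds and that $(Y,B)$ is not such a pair.
Since $Z$ determines $(Y,B)$,
\begin{align*}
p(Z\mid Y,B)&=\frac{2^{-N-\imath_{j+1}(Y')-s}}{p(Y,B)}\\
&\le2^{-N-s+2\kappa+\imath_j(Y)-\imath_{j+1}(Y')}\\
&\le2^{-N-s+2\kappa+2\Delta}=2^{-N-2\kappa}.
\end{align*}
The claim follows from Lemma~\ref{lem:hash} in Appendix~B, with
$E=(\Sigma,Y,B)$ and $\delta=3\cdot2^{-\kappa}$.

For (ii), the decoder lists all triples $(u,y',v)$ with
$$
f_j(u)=Y,\quad \imath_{j+1}(y')\le\bar H+\Delta,\quad v\in\{0,1\}^s,
$$
and picks one that $h$ maps to $(P,M)$. On $\mathcal T$, the list
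contains $Z$ and has at most
$$
2^{N-\bar H+\Delta}\cdot2^{\bar H+\Delta}\cdot2^s=2^{N+m-\kappa}
$$
members. The list, $Z$, and $\mathcal T$ are independent of~$h$. Hence
the probability that $\mathcal T$ holds and another member collides
with $Z$ is at most~$2^{-\kappa}$.
\end{proof}

Part (i) says that $P$ is as good as a fresh seed. We therefore use it
as the seed of the preceding block, and repeat. Draw
$U_K,U_{K-1}\in\{0,1\}^N$ and $S_1,\dots,S_{K-1}\in\{0,1\}^s$ uniformly
and independently. With $Y_j=f_j(U_j)$ and $B_j=B(U_j)$, define
\begin{equation}\label{eq:chain}
(U_{j-1},M_j)=h(U_j,Y_{j+1},S_j)
\end{equation}
for $j=K-1,\dots,1$. The result is shown in Figure~\ref{fig:chain}. As
in~\cite{SW}, $K$ complementary pairs give $K-1$ links and two
unconnected ends. Here the ends are the output of the first block and
the hidden part of the last.

\begin{figure}[t]
$$
\begin{array}{c@{\;}c@{\;}c@{\;}c@{\;}c@{\;}c@{\;}c}
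\boxed{U_0,Y_1}&\leftarrow&\boxed{U_1,Y_2}&\leftarrow&\cdots&
\leftarrow&\boxed{U_{K-1},Y_K}\\
&\downarrow&&\downarrow&&\downarrow&\\
&M_1&&M_2&&M_{K-1}&
\end{array}
$$
\caption{The verifier computes the boxes from right to left and sends
only the leftmost. The prover recovers them from left to right, using
one short message $M_j$ per link.}
\label{fig:chain}
\end{figure}

\begin{proposition}\label{prop:chain}
Let $P^*$ and $U^*$ be uniform on $\{0,1\}^N$, and independent of each
other and of~$\Omega$. For $1\le j\le K$, the tuple
$(\Omega,U_{j-1},Y_j,B_j)$ is within $4(K-j)2^{-\kappa}$ of
$$
\big(\Omega,\;P^*,\;f_j(U^*),\;B(U^*)\big).
$$
\end{proposition}

\begin{proof}
For $j=K$ the two laws coincide. Suppose the claim holds for $j+1$. The
string $S_j$ is independent of $(\Omega,U_j,Y_{j+1})$. Thus
$(\Omega,U_j,Y_{j+1},S_j)$ is within $4(K-j-1)2^{-\kappa}$ of the tuple
$(\Omega,U,Y',S)$ of Proposition~\ref{prop:link}. One and the same map
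takes the former to $(\Omega,U_{j-1},Y_j,B_j)$ and the latter to
$(\Omega,P,Y,B)$, and a map cannot increase distance. Now apply
Proposition~\ref{prop:link}(i) and the triangle inequality.
\end{proof}

All distances here are taken jointly with $\Omega$. This is why a single
hash function can serve every link.

\subsection{Batch protocol}

The verifier computes the chain in private. There are then $K$ rounds.
In the first, it sends $(\Omega,U_0,Y_1)$. In round $j\ge2$, it sends
$M_{j-1}$. The prover's reply in round $j$ is a guess $\hat B_j$, and
the verifier accepts if $\hat B_j=B_j$ for every~$j$.

The honest prover holds $(U_{j-1},Y_j)$ when it replies in round~$j$,
and obtains $\hat B_j$ from $Y_j$ by~(a). On receiving $M_j$, it applies
the decoder of Proposition~\ref{prop:link}(ii) to find
$(U_j,Y_{j+1})$.

The timing matters. Once $M_j$ is sent, the prover can find $U_j$, and
hence $B_j$, even if block $j$ contains a no-instance. The verifier
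withholds $M_j$ until the guess has been made.

\subsection{Error probability}

Put $\epsilon=4K2^{-\kappa}$, which bounds every distance in
Proposition~\ref{prop:chain}.

Suppose that all instances are yes-instances. Given the true
$(U_{j-1},Y_j,M_j)$, the decoder for link $j$ fails with probability at
most $\epsilon+3\cdot2^{-\kappa}$. Given the true $Y_j$, the decoder for
$B_j$ fails with probability at most $\epsilon+g2^{-\kappa}$. If none of
these events occurs, every reply is correct. The completeness error is
therefore at most
$$
(8K^2+3K+gK)2^{-\kappa}\le13k^2\,2^{-\kappa}\le2^{-\lambda}.
$$

The simulator runs the verifier and supplies the replies
$\hat B_j=B_j$. The verifier's messages do not depend on the replies, so
the simulated and real views agree whenever the honest prover is
correct. The simulation error is thus also at most~$2^{-\lambda}$.

Suppose now that some instance is a no-instance, and let $J$ be the
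first block that contains one. This index is a function of~$\Sigma$.
Fix any prover. By~\eqref{eq:chain}, everything it has received when it
replies in round $j$ is a function of
$$
(\Omega,U_{j-1},Y_j)\quad\text{and}\quad S_1,\dots,S_{j-1}.
$$
The strings $S_1,\dots,S_{j-1}$ and the prover's coins are independent
of $(\Omega,U_{j-1},Y_j,B_j)$. Proposition~\ref{prop:chain} and
property~(b) then give
$$
\Pr[J=j,\ \hat B_j=B_j]\le2\cdot2^{-\kappa}\Pr[J=j]+\epsilon.
$$
Summing over $j$, the soundness error is at most
$(2+4K^2)2^{-\kappa}\le2^{-\lambda}$.

\subsection{Communication}

Let $|\Sigma|$ be the length of the description of~$\Sigma$. The matrix
$h$ takes $3N+s+m-1$ bits, and $(U_0,Y_1)$ takes $2N$. The later
messages take $(K-1)m$ bits, and the replies $K\kappa$. The total is at
most
\begin{equation}\label{eq:comm}
|\Sigma|+5N+K(6\Delta+10\kappa).
\end{equation}
The length $N$ of a block is paid only a constant number of times. Each
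further block costs an amount proportional to $\Delta+\kappa$.

\subsection{Complexity}

The verifier evaluates $gK\le2k$ circuits and computes $K-1$ Toeplitz
products. The simulator does the same. The number of random bits they
use, apart from those for $\Sigma$, is also bounded
by~\eqref{eq:comm}. Only the prover needs the number $\bar H$, which it
can compute from the instances.

\section{Instances with Arbitrary Entropies}

If the instances are cut into blocks in the order given, then $\Delta$
may have to be of order~$N$, and \eqref{eq:comm} saves nothing. The
verifier cannot sort the instances by entropy. A random permutation
would balance the blocks, but its description is longer than $k$ bits.
It turns out that cyclic shifts are enough.

Let $K\le k$ be a power of two, and let $g=\lceil k/K\rceil$. Write the
instances in an array $x(a,j)$ with $g$ rows and $K$ columns, filling
any empty cells with copies of~$x_1$. Let
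$\Sigma=(\sigma_1,\dots,\sigma_g)$ consist of independent uniform
residues modulo~$K$. Block $j$ is
$$
x(1,j+\sigma_1),\ \dots,\ x(g,j+\sigma_g),
$$
with column indices read modulo~$K$. Every cell lies in exactly one
block, and $gK\le2k$.

\begin{proposition}\label{prop:balance}
For arbitrary instances $x_1,\dots,x_k$, these blocks are
$\Delta$-balanced with $\Delta=\lceil\ell\sqrt{g\kappa}\,\rceil$.
\end{proposition}

\begin{proof}
Let $\imath_x(y)=-\log\Pr[f_x(V)=y]$ for $V$ uniform on $\{0,1\}^\ell$,
and let $H_x$ be the entropy of $f_x(V)$. Fix $j$, write
$U=(V_1,\dots,V_g)$, and put $z_a=x(a,j+\sigma_a)$. Then
$$
\imath_j(f_j(U))=\sum_{a=1}^g\imath_{z_a}\big(f_{z_a}(V_a)\big).
$$
The $a$th term depends only on $(\sigma_a,V_a)$, so the terms are
independent. Each lies in $[0,\ell]$. Since $z_a$ is a uniformly chosen
entry of row $a$, the sum has mean
$$
\bar H=\frac1K\sum_{a=1}^g\sum_{i=1}^K H_{x(a,i)},
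$$
which is the same for all~$j$. By Hoeffding's inequality, the
probability in~\eqref{eq:balanced} is at most
$2e^{-2\Delta^2/(g\ell^2)}\le2e^{-2\kappa}\le2^{-\kappa}$.
\end{proof}

This leads to our main result.

\begin{proposition}\label{prop:main}
Let $\Pi\in\SZK$. For all $n$, $k$, $\lambda$ and $1\le r\le k$, there
is a batch protocol for $\Pi$ with at most $r$ rounds whose
completeness, simulation and soundness errors are at most
$2^{-\lambda}$. Its communication is
$$
O\big(\ell\,(k/r+\sqrt{\kappa kr}\,)\big),
$$
where $\kappa=\lambda+2\lceil\log k\rceil+4$ and $\ell$ is bounded by a
polynomial in $n$ and $\kappa$ that depends only on~$\Pi$.
\end{proposition}

\begin{proof}
Let $K$ be the largest power of two not exceeding $r$, and run the
protocol of Section~\ref{sec:method} on the blocks above. Its errors
were bounded there. In~\eqref{eq:comm} we have
$|\Sigma|=g\log K\le g\ell=N$ and $\kappa\le\ell\le\Delta$. The
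communication is therefore $O(g\ell+K\ell\sqrt{g\kappa})$. Finally,
$g\le2k/K$ and $r/2<K\le r$.
\end{proof}

We have thus proved~\eqref{eq:main}. Since $k^{2/3}p\le k+p^3$ for all
$p\ge0$, the choice $r=\lfloor k^{1/3}\rfloor$ also gives communication
$k+\poly(n,\lambda,\log k)$. This extends to all of $\SZK$ the type of
bound that~\cite{KRRSV} proved for $\NISZK$.
Table~\ref{table:exponents} compares the protocol with the converse in
Appendix~A.

\begin{table}[h]
\centering
\begin{tabular}{lcc}
\hline
rounds & lower bound & upper bound\\
\hline
constant & $1$ & $1$\\
$k^\gamma$, $0<\gamma<1/3$ & $1-\gamma$ & $1-\gamma$\\
$k^{1/3}$ & $2/3$ & $2/3$\\
unrestricted & $1/2$ & $2/3$\\
\hline
\end{tabular}
\caption{Exponent of $k$ in the communication for $\SZK$. The lower
bounds assume $\coNISZK\not\subseteq\NISZK/\poly$.}
\label{table:exponents}
\end{table}

\section{Discussion}

Several ingredients have a history besides~\cite{SW}. Hashing the seed
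of one sample together with an independent output, so that the total
entropy is known, goes back to Okamoto~\cite{Okamoto} and to Goldreich
and Vadhan~\cite{GV}. Mazor and Zhang~\cite{MZ} use the same pairing to
build pseudorandom generators from regular one-way functions. In these
works the hash value of every link is transmitted or output. Passing
one short string through all the instances by repeated hashing is the
method of~\cite{KRRSV,MNRV}, where the circuits are nearly injective.
Random shifts were used to equalize entropies by Haitner, Reingold and
Vadhan~\cite{HRV}, and a staircase plays a similar role in the universal
polar codes of Hassani and Urbanke~\cite{HU}. What we add is a chain in
which the long part of each hash value becomes the next seed, while the
short part, which absorbs the imbalance, is released only after the
prover has answered. This lets interaction replace knowledge of the
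entropies.

Two questions remain open. First, our protocol, like that
of~\cite{KRRSV}, is zero knowledge only for the honest verifier. The
general transformations to malicious verifiers~\cite{Okamoto,GSV98}
increase the communication polynomially, which may erase the saving.
Second, with an unrestricted number of rounds we have only placed the
exponent between $1/2$ and~$2/3$. The second term
of~\eqref{eq:main} comes from the $\sqrt g$ fluctuations in the entropy
of a block, and the converse does not account for these.

\section{Appendix A: Few rounds force long transcripts}

An instance of \emph{entropy approximation} ($\EA$) consists of a
circuit $X$ and an integer~$\theta$. It is a yes-instance if the entropy
of the output of $X$ on a uniform input is at least $\theta+1$, and a
no-instance if this entropy is at most $\theta-1$. The problem is
complete for $\NISZK$~\cite{GSV99}. By
$\coNISZK\subseteq\NISZK/\poly$ we mean that there are polynomial-size
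circuits mapping the yes-instances of $\EA$ to no-instances, and the
no-instances to yes-instances. No such map is known. A uniform one would
imply $\SZK=\NISZK$~\cite{GSV99}, which is false relative to an
oracle~\cite{LZ}; see also~\cite{BCHTV}.

Let $\Pi^*$ be the following problem on pairs $(a,b)$ of $\EA$ instances
of length~$n$. A pair is a yes-instance if $a$ and $b$ have the same
answer. It is a no-instance if $a$ is a yes-instance and $b$ is a
no-instance. Since $\SZK$ contains $\EA$ and is closed under Boolean
formulas~\cite{SV}, we have $\Pi^*\in\SZK$.

\begin{proposition}\label{prop:converse}
Let $k=k(n)$ be polynomially bounded. Suppose that $\Pi^*$ has a batch
protocol for $k$ instances that runs in time $\poly(n)$, with negligible
completeness and simulation errors and soundness error at most~$1/3$.
Let $r$ be its number of rounds and $c$ its communication. If
$rc\le k/2$ for all large $n$, then $\coNISZK\subseteq\NISZK/\poly$.
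\end{proposition}

The proof starts from the analysis of simulators by Aiello and
H{\aa}stad~\cite{AH} and Petrank and Tardos~\cite{PT}, in the form given
in~\cite{GV}. We apply it along a chain of inputs in which aligned and
staggered pairs alternate. The alternation is in the spirit of Kadin's
argument on the Boolean hierarchy~\cite{Kadin}, and the use of minimax
to obtain advice follows Drucker~\cite{Drucker}.

\begin{proof}
Let the verifier's coins be $\Theta\in\{0,1\}^\rho$, padded so that
$\rho\ge3$. Make the verifier accept also whenever $\Theta=0$. Its
soundness error is still at most~$1/2$. Modify the simulator so that,
when its output is not a valid accepting view, it outputs the view in
which $\Theta$ and all replies are zero. It now produces a valid
accepting view on every input, and its error remains negligible.

For an input tuple $\mathbf x$, let $T_i$ denote the first $i$ messages
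of the simulated view, and let $A_j$ be the $j$th reply. Define
\begin{align*}
\Phi(\mathbf x)&=\sum_{j=1}^rH(T_{2j}),\\
\Psi(\mathbf x)&=H(\Theta,T_{2r})+\sum_{j=1}^rH(T_{2j-1}).
\end{align*}
Each is the output entropy of a circuit that can be computed from
$\mathbf x$ in polynomial time, by concatenating truncations of
independent runs of the simulator. Note that $0\le\Phi\le rc$. Put
\begin{align*}
D(\mathbf x)&=\rho+\Phi(\mathbf x)-\Psi(\mathbf x)\\
&=\rho+\sum_{j=1}^rH(A_j\mid T_{2j-1})-H(\Theta,T_{2r}).
\end{align*}
We claim that for large $n$,
\begin{equation}\label{eq:gap}
\begin{aligned}
D(\mathbf x)&\le1/8&&\text{if all pairs are yes-instances,}\\
D(\mathbf x)&\ge1&&\text{if some pair is a no-instance.}
\end{aligned}
\end{equation}

In a real interaction, the verifier's messages are determined by
$\Theta$ and the earlier replies, and $A_j$ is independent of $\Theta$
given $T_{2j-1}$. By the chain rule, the expression for $D$ vanishes on
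the real view. The simulated view is at negligible distance from it, and
$D$ involves polynomially many entropies of polynomially long strings.
The first line of~\eqref{eq:gap} follows.

For the second line, let $S$ be the law of the simulated view. Consider
the prover that draws $A_j$ from its conditional law under $S$ given
$T_{2j-1}$. Against the real verifier, it produces a view $v$ in the
support of $S$ with probability
$$
Q(v)=2^{-\rho}\prod_{j=1}^rS(a_j\mid t_{2j-1}).
$$
Hence $D=\sum_vS(v)\log\big(S(v)/Q(v)\big)$. Every view in the support
of $S$ is accepting, so soundness gives this support probability at most
$1/2$ under~$Q$. The log-sum inequality then yields $D\ge1$.

Fix a large $n$. We may assume that $\EA$ has both yes- and no-instances
of length $n$, since otherwise the desired map is trivial. A tuple
$\mathbf x$ has $2k$ positions, which we order as
$$
b_1,a_1,b_2,a_2,\dots,b_k,a_k.
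$$
A \emph{test} $\tau$ consists of a choice of $\Phi$ or $\Psi$, a
position, and an assignment of length-$n$ strings to the other
positions. Let $F_\tau(z)$ be the value of the chosen function when $z$
is placed in the free position. We next show that for any distributions
$\mu_{\rm Y}$ on yes-instances and $\mu_{\rm N}$ on no-instances of
$\EA$, some test satisfies
\begin{equation}\label{eq:test}
\mathbb E_{z\sim\mu_{\rm N}}F_\tau(z)\ge
\mathbb E_{z\sim\mu_{\rm Y}}F_\tau(z)+1/8.
\end{equation}

Suppose that no test does. For $t=0,\dots,2k$, draw the first $t$
positions from $\mu_{\rm N}$ and the rest from $\mu_{\rm Y}$, all
independently. Let $\Phi_t$, $\Psi_t$ and $D_t$ be the resulting
expectations. Averaging over the positions that do not change gives
$$
\Phi_{t+1}\le\Phi_t+1/8,\qquad\Psi_{t+1}\le\Psi_t+1/8
$$
for all $t<2k$. When $t$ is even, every pair is a yes-instance of
$\Pi^*$. When $t$ is odd, exactly one pair is a no-instance. So for odd
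$t$, \eqref{eq:gap} implies
\begin{align*}
\Phi_{t+1}-\Phi_t&=(D_{t+1}-D_t)+(\Psi_{t+1}-\Psi_t)\\
&\le(1/8-1)+1/8=-3/4.
\end{align*}
Adding all $2k$ steps, we get $\Phi_{2k}\le\Phi_0-5k/8$. This
contradicts $0\le\Phi\le rc\le k/2$, and proves~\eqref{eq:test}.

Now consider the finite zero-sum game in which one player picks a test,
the other picks a yes-instance $a$ and a no-instance $b$, and the payoff
is $F_\tau(b)-F_\tau(a)$. By~\eqref{eq:test} and the minimax theorem,
there is a distribution on tests with
$$
\mathbb E_\tau F_\tau(b)\ge\mathbb E_\tau F_\tau(a)+1/8
$$
for all such $a$ and~$b$. All values of $F_\tau$ lie in $[0,L]$ for some
$L=\poly(n)$. By Hoeffding's inequality and a union bound over the $2^n$
strings $z$, there is a list of $q=O(nL^2)$ tests, with $q\ge48$, on
which the average of $F_\tau(z)$ differs from $\mathbb E_\tau F_\tau(z)$
by at most $1/32$ for every~$z$.

Let $X_z$ concatenate independent outputs of the $q$ corresponding
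circuits. Its entropy is the sum of $F_\tau(z)$ over the list, so
$$
H(X_b)\ge H(X_a)+q/16\ge H(X_a)+3
$$
for every yes-instance $a$ and no-instance~$b$. With
$\theta=\lceil\max_aH(X_a)\rceil+1$, the map $z\mapsto(X_z,\theta)$
exchanges the answers of $\EA$. It is computable in polynomial time
given the list and $\theta$ as advice.
\end{proof}

Assume that $\coNISZK\not\subseteq\NISZK/\poly$, and fix $\delta>0$.
Taking $\lambda=n$ and $k$ a large enough power of $n$ shows that
$\Pi^*$ has no family of batch protocols with errors $2^{-\lambda}$ and
$$
rc\le k^{1-\delta}\poly(n,\lambda,\log k).
$$
We may take $r\le c$, since empty rounds can be dropped. Communication
$k^{1/2-\delta}\poly(n,\lambda,\log k)$ is therefore impossible with any
number of rounds. These are the lower bounds in
Table~\ref{table:exponents}.

\section{Appendix B}

We need the following standard form of the leftover hash
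lemma~\cite{HILL}, and include its short proof.

\begin{lemma}\label{lem:hash}
Let $Z$ and $E$ be finitely valued random variables with
$$
\Pr\big[p(Z\mid E)>2^{-N-2\kappa}\big]\le\delta.
$$
Let $h$ be a random function, independent of $(Z,E)$, and let $h_1$ be
its first $N$ output bits. Suppose that
$\Pr[h_1(z)=h_1(z')]\le2^{-N}$ whenever $z\ne z'$. Then $(h,E,h_1(Z))$
is within $\delta+2^{-\kappa}$ of $(h,E,P^*)$, where $P^*$ is an
independent uniform $N$-bit string.
\end{lemma}

\begin{proof}
Fix a value $e$ of $E$. Let $q(z)=p(z\mid e)$ when this is at most
$2^{-N-2\kappa}$, and let $q(z)=0$ otherwise. Write $w$ for the total
mass of $q$, and $q_h$ for its image under~$h_1$. The collision bound
gives
$$
\mathbb E\sum_v\big(q_h(v)-w2^{-N}\big)^2\le\sum_zq(z)^2
\le2^{-N-2\kappa}.
$$
By the Cauchy--Schwarz inequality,
$\mathbb E\sum_v|q_h(v)-w2^{-N}|\le2^{-\kappa}$. Restoring the omitted
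mass adds at most $2(1-w)$ to this $\ell_1$ distance. It remains to
halve and to average over $e$, noting that $1-w$ has mean at
most~$\delta$.
\end{proof}

\end{document}
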